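\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theoremABC}{Theorem}
\renewcommand{\thetheoremABC}{\Alph{theoremABC}}
\newtheorem{corABC}{Corollary}
\renewcommand{\thecorABC}{\Alph{corABC}}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}[defi]{Remark}
\theoremstyle{plain}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lemma}[defi]{Lemma}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Ycal}{\mathcal{Y}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Symp}{Symp}

\title{The BCOV class of a polarized family is aspherical}
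\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in every smooth family of polarized K\"ahler manifolds, the
alternating sum of the Griffiths classes comes from the fundamental group of
the base. The reason is symplectic: the vertical Chern number $c_1c_n$ of a
Hamiltonian fibration over the two-sphere is zero. We deduce the
Carlson--Toledo conjecture for compact K\"ahler bases of families with
infinite monodromy whose odd cohomology is of classical type, with no
condition on the even cohomology, and likewise with the parities exchanged.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:intro}

Carlson and Toledo conjectured that an infinite K\"ahler group has,
virtually, a nonzero second Betti number; see \cite{Kollar}. Reznikov
\cite{Reznikov}, and then Klingler, Koziarz and Maubon \cite{KKM}, approached
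this through variations of Hodge structure. A nonconstant variation on a
compact K\"ahler manifold has a nonzero class in degree two, the first Chern
class of its Griffiths line bundle. The problem is to know whether such
classes come from the fundamental group. This paper deals with the variations
defined by smooth families.

\begin{defi}\label{def:family}
A \emph{polarized family} consists of:
\begin{itemize}
\item a proper holomorphic submersion $f\colon\Ycal\to X$ onto a connected
complex manifold, with connected fibers of complex dimension $n\geq1$;
\item a closed $2$-form on $\Ycal$ that is a K\"ahler form on every fiber.
\end{itemize}
Let $\Hcal^{p,q}=R^qf_*\Omega^p_{\Ycal/X}$ be its Hodge bundles. Its
\emph{Griffiths classes} and its \emph{BCOV class} are the elements of
$H^2(X;\rr)$ given by
\[
g_k=\sum_{p+q=k}p\,c_1(\Hcal^{p,q}),\qquad
g_{\rm BCOV}=\sum_k(-1)^kg_k .
\]
\end{defi}

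Smooth projective morphisms with connected fibers are examples. The base need
not be compact.

A class in $H^2(X;\rr)$ is \emph{aspherical} if it vanishes on every
continuous map $S^2\to X$. By Hopf's exact sequence
$\pi_2(X)\to H_2(X)\to H_2(\pi_1X)\to0$, this means that it is pulled back
from a unique class in $H^2(\pi_1X;\rr)$. Period maps are constant on
holomorphic spheres. But a period domain usually has a nontrivial $\pi_2$, and
this says nothing about other spheres. Our main result is the following.

\begin{theoremABC}\label{th:BCOV}
The BCOV class of every polarized family is aspherical.
\end{theoremABC}

There is no assumption on the dimension, the Hodge numbers, the canonical
bundle of the fibers or the monodromy group. Over a smooth sphere in $X$ the
family is no longer holomorphic, but it is still a Hamiltonian fibration.
Theorem~\ref{th:BCOV} will follow from a statement about those.

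\begin{theoremABC}\label{th:Ham}
Let $P\to S^2$ be a Hamiltonian fibration whose fiber is a closed connected
symplectic manifold of dimension $2n$. Its vertical tangent bundle $T^v$
satisfies
\[
\int_Pc_1(T^v)\,c_n(T^v)=0 .
\]
\end{theoremABC}

The classes $g_k$ are semipositive, so their alternating sum may involve
cancellation. To rule this out it is enough to control one parity.

\begin{defi}\label{def:classical}
A polarized family is \emph{classical in degree $k$} if one of the following
holds:
\begin{itemize}
\item the Hodge decomposition of $R^kf_*\cc$ is flat;
\item $k=2m+1$, and only the types $(m+1,m)$ and $(m,m+1)$ occur;
\item $k=2m$, only the types $(m+1,m-1)$, $(m,m)$ and $(m-1,m+1)$ occur, and
$h^{m+1,m-1}\leq1$.
\end{itemize}
\end{defi}

\begin{corABC}\label{cor:Toledo}
Assume that a polarized family is classical in all odd degrees, or in all even
degrees. Then $g=\sum_kg_k$ is aspherical. If moreover $X$ is compact
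K\"ahler, and $r$ is the maximal rank of the period map of
$\bigoplus_kR^kf_*\rr$, then
\[
H^{2j}(\pi_1X;\rr)\neq0\qquad\text{for }1\leq j\leq r .
\]
In particular, if the monodromy is infinite then $b_2(\pi_1X)>0$, so that
$\pi_1X$ satisfies the Carlson--Toledo conjecture. If the period map is an
immersion, then $X$ has a K\"ahler form with aspherical class.
\end{corABC}

The corollary covers, for instance:
\begin{itemize}
\item families of any dimension in which only the middle cohomology varies;
\item families of any dimension whose fibers have no odd cohomology;
\item all families of threefolds with $h^{2,0}\leq1$, and all families of
threefolds or fourfolds with $h^{3,0}=0$.
\end{itemize}
In small dimension one can separate the Hodge bundles from each other.

\begin{corABC}\label{cor:all}
All the classes $c_1(\Hcal^{p,q})$ of a polarized family are aspherical in each
of the following cases:
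\begin{enumerate}
\item $n=3$, and $h^{2,0}\leq1$ or $h^{3,0}=0$;
\item $n=4$, $h^{2,0}\leq1$, $h^{3,0}=0$, and the fibers have $h^{4,0}=0$ or
trivial canonical bundle.
\end{enumerate}
\end{corABC}

The second case includes rationally connected fourfolds and strict
Calabi--Yau fourfolds. On the symplectic side, we get the following for
Hirzebruch's $\chi_y$-genus.

\begin{corABC}\label{cor:chi}
If $P\to S^2$ is a Hamiltonian fibration with closed connected fiber $M$ of
real dimension at most six, then $\chi_y(P)=(1-y)\chi_y(M)$. In particular
$P$ and $M$ have the same Todd genus.
\end{corABC}

Let us be clear about the limits of these results. We do not prove that each
$g_k$ is aspherical. Nor do we prove the Carlson--Toledo conjecture in
general: besides the parity hypothesis, Corollary~\ref{cor:Toledo} needs a
family that is smooth over all of $X$.

\subsection{Related work}

When the period domain is Hermitian symmetric it is contractible, and
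asphericity is classical. The papers \cite{Reznikov,KKM} go beyond this case.
They treat abstract variations, under hypotheses on the monodromy group or on
the Hodge structure. Horizontal representatives of classes in $\pi_2$ of many
period domains are constructed in \cite[Sec.~5]{KKM}, so horizontality of a
sphere does not force it to be null-homotopic. Our argument uses the family
itself and not its period map.

The BCOV class originates in \cite{BCOV}. Its expression as a fiber integral of
$c_1c_n$ is well known \cite{BCOV,FLY,Mordant}, and rests on the same formal
identity as the Libgober--Wood formula \cite{LW}.

Characteristic numbers of Hamiltonian fibrations were introduced by Lalonde,
McDuff and Polterovich \cite{LMP}. For fibrations defined by circle actions,
Theorem~\ref{th:Ham} follows from the rigidity of the $\chi_y$-genus
\cite{Kosniowski,HT}. For fibers with $c_1=0$ it follows from the grading
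argument of Seidel \cite{Seidel}. Our main input is the invertibility of
Seidel's operator \cite{Seidel,LMP,McDuff}. The splitting of the quantum
product into a vertical and a horizontal part is taken from \cite{McDuff}. The
commutation relation in Section~\ref{sec:quantum} is a first order form of the
familiar compatibility between shift operators and the quantum connection
\cite{BMO,Iritani}.

\subsection{Organization of the paper}

Section~\ref{sec:background} states the results that we quote, and
Section~\ref{sec:outline} explains the idea of the proof. In
Section~\ref{sec:Euler} we write the Chern number $c_1c_n$ as a trace. In
Section~\ref{sec:quantum} we show that this trace vanishes, which proves
Theorem~\ref{th:Ham}. Theorem~\ref{th:BCOV} and the corollaries are proved in
Section~\ref{sec:Hodge}. Section~\ref{sec:relation} contains examples and a
reformulation in terms of symplectic mapping class groups.

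\section{Some background}
\label{sec:background}

Cohomology has real coefficients unless stated otherwise.

\subsection{Hodge bundles}
\label{ssec:Hodge_background}

Consider a polarized family. The Lefschetz decomposition of $R^kf_*\rr$ is
flat. Putting the Hodge--Riemann form on each summand, with the appropriate
sign, makes $R^kf_*\rr$ a polarized real variation of Hodge structure. We call
its flat polarization $Q_k$. As smooth complex bundles,
\begin{equation}\label{eq:Hodge_sym}
R^kf_*\cc=\bigoplus_{p+q=k}\Hcal^{p,q},\qquad
\Hcal^{q,p}=\overline{\Hcal^{p,q}},\qquad
\Hcal^{p,q}\simeq\Hcal^{n-q,n-p}.
\end{equation}
The class $g_k$ is the first Chern class of $\bigotimes_{p\geq1}\det F^p$,
where $F^\bullet$ is the Hodge filtration.

\begin{theo}[Griffiths {\cite[Sec.~7]{Griffiths}}]\label{th:Griffiths}
The class $g_k$ is represented by a closed semipositive $(1,1)$-form. At each
point, its kernel is the kernel of the differential of the period map of
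$R^kf_*\rr$.
\end{theo}

\subsection{Hamiltonian fibrations}
\label{ssec:Ham_background}

A \emph{Hamiltonian fibration} over $S^2$ is a smooth bundle
$\pi\colon P\to S^2$, with closed connected fiber $M$, together with a closed
$2$-form $\Omega$ that is symplectic on each fiber. These are the bundles
obtained by clutching with a loop in $\Ham(M)$, see \cite[Sec.~1.1]{McDuff}.
After adding to $\Omega$ a large multiple of an area form of $S^2$, we assume
that it is positive on the $\Omega$-orthogonal complement of
$T^v=\ker d\pi$. It is then symplectic.

Choose an $\Omega$-compatible complex structure on $T^v$, and extend it by the
complex structure of $S^2$ on the orthogonal complement. This gives an
$\Omega$-compatible almost complex structure $J$ for which $\pi$ is
holomorphic.

Let $\iota\colon M\to P$ be the inclusion of a fiber, and
$\iota_!\colon H^*(M)\to H^{*+2}(P)$ its Gysin map. We write
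\[
h=\iota_!1,\qquad c=c_1(T^v),\qquad e=c_n(T^v).
\]
Thus $h$ is the pullback of the positive generator of $H^2(S^2;\zz)$, the class
$e$ is the Euler class of $T^v$, and $c_1(TP)=c+2h$. One has
$hx=\iota_!\iota^*x$. The complement of a fiber retracts onto another fiber, so
the sequence
\begin{equation}\label{eq:Wang}
H^{*-2}(M)\xrightarrow{\ \iota_!\ }H^*(P)\xrightarrow{\ \iota^*\ }H^*(M)
\end{equation}
is exact.

\subsection{Gromov--Witten invariants and the Seidel operator}
\label{ssec:GW_background}

We work over the Novikov field
\[
\Lambda=\Big\{\sum_ia_iT^{r_i}\ :\ a_i,r_i\in\rr,\ r_i\to+\infty\Big\}.
\]
The \emph{constant term} of an element of $\Lambda$ is its coefficient of
$T^0$.

For $\beta\in H_2(P;\zz)$, let $\langle x,y\rangle_\beta$ and
$\langle x,y,z\rangle_\beta$ be the genus zero Gromov--Witten invariants of
$(P,\Omega)$. They exist for all closed symplectic manifolds and have the
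following standard properties; see \cite{FO} and \cite{McDuff}.
\begin{enumerate}
\item[(GW1)] $\langle x,y,z\rangle_0=\int_Pxyz$. If $\beta\neq0$ carries a
nonzero invariant, it is represented by a $J$-holomorphic stable map. In
particular $\Omega(\beta)>0$ and $h(\beta)\geq0$. Only finitely many such
classes have $\Omega(\beta)$ below a given bound.
\item[(GW2)] $\langle x,y\rangle_\beta=0$ unless
$|x|+|y|=2n+2c_1(TP)(\beta)$.
\item[(GW3)] $\langle\alpha,x,y\rangle_\beta
=\alpha(\beta)\langle x,y\rangle_\beta$ for $\alpha\in H^2(P)$ and
$\beta\neq0$.
\item[(GW4)] The product on $H^*(P)\otimes\Lambda[[t]]$ defined by
\[
\int_P(x*y)\,z=\sum_\beta\langle x,y,z\rangle_\beta\,
T^{\Omega(\beta)}\,t^{h(\beta)}
\]
is associative and graded commutative.
\end{enumerate}
For a class with $h(\beta)=1$, define an endomorphism $\Scal_\beta$ of $H^*(M)$
by
\[
\int_M(\Scal_\beta a)\,b=\langle\iota_!a,\iota_!b\rangle_\beta .
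\]
By (GW2), this vanishes unless $|a|+|b|=2n+2c(\beta)$. Hence
\begin{equation}\label{eq:degree}
\Scal_\beta\big(H^k(M)\big)\subset H^{k-2c(\beta)}(M).
\end{equation}

\begin{theo}[\cite{Seidel,LMP,McDuff}]\label{th:Seidel}
For every Hamiltonian fibration over $S^2$, the \emph{Seidel operator}
\[
\Scal=\sum_{h(\beta)=1}\Scal_\beta\,T^{\Omega(\beta)}
\]
is an invertible endomorphism of $H^*(M)\otimes\Lambda$.
\end{theo}

For arbitrary closed $M$ this is \cite[Def.~2.1 and Cor.~2.6]{McDuff}, in the
numbering of the arXiv version. Our operator is obtained from the one there by
Poincar\'e duality, the change of rings $e^{-B}\mapsto T^{\Omega(B)}$, and
multiplication by a power of $T$.

\section{Informal outline}
\label{sec:outline}

The ring $H^*(P)$ is a free module over $R=\rr[h]/(h^2)$. We think of it as a
first order deformation of $H^*(M)$, with parameter $h$. Multiplication by $c$
is then a matrix $a+ha'$. The fiberwise Lefschetz formula identifies the Chern
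number of Theorem~\ref{th:Ham} with the supertrace of the derivative $a'$.

Nothing in algebraic topology makes this supertrace vanish. So we deform the
cup product to the quantum product of $P$, and expand it in the variable $t$
which records the degree of curves over the base. Quantum multiplications by
$h$ and by $c$ commute. At order one in $t$, their commutator involves the
counts of sections, that is, the Seidel operator. If $A+hA'$ is the part of
order zero of quantum multiplication by $c$, the outcome is
\[
A'=\mu-\Scal^{-1}\mu\Scal+[A,\Psi]
\]
for some operator $\Psi$, where $\mu$ is half the grading operator. The right
hand side has trace zero. Since $a'$ is the constant term of $A'$, so does
$a'$. We never need to compute a Gromov--Witten invariant.

The index theorem for families then turns the Chern number into the degree of
the BCOV class.

\section{The vertical Euler class as a trace}
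\label{sec:Euler}

Fix a Hamiltonian fibration, and put $H=H^*(M)$. The operator $\Scal$ vanishes
on the kernel of $\iota_!$. By Theorem~\ref{th:Seidel}, $\iota_!$ is therefore
injective, and its adjoint $\iota^*$ is surjective. This is the additive
splitting theorem of \cite{LMP,McDuff}. Choose a degree preserving linear map
$j\colon H\to H^*(P)$ with $\iota^*j=\mathrm{id}$. By \eqref{eq:Wang},
\begin{equation}\label{eq:split}
H^*(P)=j(H)\oplus\iota_!(H),\qquad h\,j(x)=\iota_!x,\qquad h\,\iota_!x=0 .
\end{equation}
In particular $j$ takes a basis of $H$ to a basis of $H^*(P)$ over
$R=H^*(S^2)=\rr[h]/(h^2)$.

For $\alpha\in H^2(P)$, define endomorphisms $a_\alpha$ and $a'_\alpha$ of $H$,
of degrees $2$ and $0$, by
\begin{equation}\label{eq:a}
\alpha\,j(x)=j(a_\alpha x)+\iota_!(a'_\alpha x).
\end{equation}
If an endomorphism preserves the parity of degrees, we write $\tr^+$ and
$\tr^-$ for its traces on the even and odd parts, and $\str=\tr^+-\tr^-$. The
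next lemma is a form of the Lefschetz formula for the transfer \cite{BG}.

\begin{lemma}\label{lem:Euler}
For every $\alpha\in H^2(P)$, one has $\int_P\alpha\,e=\str a'_\alpha$.
\end{lemma}

\begin{proof}
Let $(x_i)$ be a homogeneous basis of $H$, and $u_i=j(x_i)$. Let
$p_1,p_2\colon P\times_{S^2}P\to P$ be the projections, and
$\Delta\colon P\to P\times_{S^2}P$ the diagonal, whose normal bundle is $T^v$.
All the Gysin maps below have even degree.

The Leray--Hirsch theorem for $p_2$ allows us to write
\[
\Delta_!1=\sum_ip_1^*u_i\cdot p_2^*v_i,\qquad |v_i|=2n-|u_i| .
\]
For $y\in H^*(P)$, multiply by $p_2^*y$ and apply $(p_1)_!$. The left hand side
becomes $(p_1)_!\Delta_!y=y$, so that
\[
y=\sum_iu_i\cdot\pi^*\pi_!(v_iy).
\]
Thus $y\mapsto\pi_!(v_iy)\in R$ is the $i$-th coordinate of $y$ in the
$R$-basis $(u_i)$.

On the other hand,
$e=\Delta^*\Delta_!1=\sum_iu_iv_i=\sum_i(-1)^{|u_i|}v_iu_i$. Using
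\eqref{eq:a}, we obtain
\[
\pi_!(\alpha e)=\sum_i(-1)^{|u_i|}\pi_!(v_i\cdot\alpha u_i)
=\str a_\alpha+h\str a'_\alpha .
\]
Integrating over $S^2$ gives the result.
\end{proof}

\section{The quantum product to first order}
\label{sec:quantum}

We use \eqref{eq:split} to write endomorphisms of $H^*(P)\otimes\Lambda$ as
$2\times2$ matrices whose entries are endomorphisms of $H\otimes\Lambda$, with
the summand $j(H)$ first. The upper right entry of an operator $F$ is then
$\iota^*F\iota_!$. For $\alpha\in H^2(P)$, let
\[
\Scal^\alpha=\sum_{h(\beta)=1}\alpha(\beta)\,\Scal_\beta\,T^{\Omega(\beta)} .
\]
Note that $\Scal^h=\Scal$. All the operators of this section preserve parity.

\begin{prop}\label{prop:trace}
For every $\alpha\in H^2(P)$ and for both signs, $\tr^\pm a'_\alpha$ is the
constant term of $\tr^\pm(\Scal^{-1}\Scal^\alpha)$.
\end{prop}

\begin{proof}
Expand the operators of quantum multiplication in powers of $t$:
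\[
h*{}=N+tB+O(t^2),\qquad\alpha*{}=C_0+tC_1+O(t^2).
\]
By (GW3), nonzero classes with $h(\beta)=0$ do not contribute to $h*{}$. So $N$
is the cup product with $h$. By (GW4) the two operators commute, which at
orders zero and one reads
\begin{equation}\label{eq:commute}
[N,C_0]=0,\qquad[N,C_1]+[B,C_0]=0 .
\end{equation}

Let us write the four operators as matrices. Equation \eqref{eq:split} gives
$N$, and the first relation in \eqref{eq:commute} then gives the shape of
$C_0$:
\[
N=\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad
C_0=\begin{pmatrix}A&0\\A'&A\end{pmatrix}.
\]
By (GW1), the constant term of $C_0$ is the cup product with $\alpha$. Hence
the constant term of $A'$ is $a'_\alpha$. Next, for $a,b\in H$, (GW3) gives
\[
\int_M(\iota^*C_1\iota_!a)\,b=\int_P(C_1\iota_!a)\,\iota_!b
=\sum_{h(\beta)=1}\alpha(\beta)\,\langle\iota_!a,\iota_!b\rangle_\beta\,
T^{\Omega(\beta)} .
\]
That is, $\iota^*C_1\iota_!=\Scal^\alpha$. The same computation applies to $B$,
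with $h$ in place of $\alpha$. Therefore, for some operator $B_{11}$,
\[
B=\begin{pmatrix}B_{11}&\Scal\\ \ast&\ast\end{pmatrix},\qquad
C_1=\begin{pmatrix}\ast&\Scal^\alpha\\ \ast&\ast\end{pmatrix}.
\]

The first row of $[N,C_1]$ is $(-\Scal^\alpha,\ 0)$. The first row of $[B,C_0]$
is
\[
\big(B_{11}A+\Scal A'-AB_{11},\ \ \Scal A-A\Scal\big).
\]
The second relation in \eqref{eq:commute} thus yields
\[
\Scal A=A\Scal,\qquad\Scal A'=\Scal^\alpha+[A,B_{11}] .
\]
By Theorem~\ref{th:Seidel} we can multiply the second identity on the left by
$\Scal^{-1}$, which commutes with $A$ by the first one. We get
\[
A'=\Scal^{-1}\Scal^\alpha+[A,\Scal^{-1}B_{11}] .
\]
So $\tr^\pm A'=\tr^\pm(\Scal^{-1}\Scal^\alpha)$ in $\Lambda$, and it remains to
take constant terms.
\end{proof}

\begin{prop}\label{prop:vanishing}
One has $\tr^+a'_c=\tr^-a'_c=0$.
\end{prop}

\begin{proof}
Let $\mu$ act on $H^k(M)$ by multiplication by $k/2$. By \eqref{eq:degree},
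$\Scal_\beta\mu-\mu\Scal_\beta=c(\beta)\Scal_\beta$. Summing over $\beta$ gives
$\Scal^c=\Scal\mu-\mu\Scal$. Hence
\[
\Scal^{-1}\Scal^c=\mu-\Scal^{-1}\mu\Scal .
\]
This has trace zero on the even part and on the odd part, and
Proposition~\ref{prop:trace} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:Ham}]
By Lemma~\ref{lem:Euler} and Proposition~\ref{prop:vanishing},
$\int_Pc\,e=\str a'_c=0$.
\end{proof}

\begin{remark}\label{rem:valuation}
For $\alpha=[\Omega]$ one has $\Scal^\alpha=T\,d\Scal/dT$, so that
$\tr^\pm(\Scal^{-1}\Scal^\alpha)$ is the logarithmic derivative of the
determinant of $\Scal$ on the even or odd part. Writing $\val$ for the lowest
exponent of $T$, we get
\[
\int_P[\Omega]\,e=\val\det\big(\Scal|_{H^{\rm even}}\big)
-\val\det\big(\Scal|_{H^{\rm odd}}\big).
\]
The right hand side is therefore a characteristic number.
\end{remark}

\section{Hodge bundles over spheres}
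\label{sec:Hodge}

\subsection{The BCOV class}
\label{ssec:BCOV}

Let $P\to S^2$ be a Hamiltonian fibration, and let $x_1,\ldots,x_n$ be the
Chern roots of $T^v$. Put
\[
Q_y(x)=\frac{x(1+ye^{-x})}{1-e^{-x}},\qquad
D(y)=\int_P\prod_{i=1}^nQ_y(x_i)=\sum_{p=0}^nm_p\,y^p,
\]
so that $m_p=\int_P\mathrm{td}(T^v)\,\mathrm{ch}\big(\bigwedge^p(T^v)^*\big)$.

\begin{lemma}\label{lem:D}
One has $D'(-1)=0$, and $m_{n-p}=(-1)^{n+1}m_p$.
\end{lemma}

\begin{proof}
We have $Q_{-1}(x)=x$ and
$\partial_yQ_y(x)=x/(e^x-1)=1-x/2+x^2/12+\cdots$. The derivative of the
integrand at $y=-1$ is therefore
\[
\sum_i\frac{x_i}{e^{x_i}-1}\prod_{l\neq i}x_l
=c_{n-1}-\frac n2\,c_n+\frac1{12}\,c_1c_n+\cdots,
\]
where the omitted terms have degree above $2n+2$. Hence
$D'(-1)=\frac1{12}\int_Pc_1c_n$, which is zero by Theorem~\ref{th:Ham}. For the
second claim, the identity $Q_y(-x)=yQ_{1/y}(x)$ gives
$(-1)^{n+1}D(y)=y^nD(1/y)$.
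\end{proof}

Consider now a polarized family, and a map $s\colon S^2\to X$. Up to homotopy
we may take $s$ smooth. Let
\[
d^{p,q}=\int_{S^2}s^*c_1(\Hcal^{p,q}).
\]

\begin{proof}[Proof of Theorem~\ref{th:BCOV}]
The pullback $P=s^*\Ycal$ is a smooth bundle over $S^2$. The closed form of
Definition~\ref{def:family} makes it a Hamiltonian fibration. The complex
structures of the fibers are compatible with this form, so they define the
Chern classes of $T^v$ used above.

The fiberwise Dolbeault complexes with values in $\Omega^p$ form a smooth
family of elliptic complexes over $S^2$, with cohomology bundles
$s^*\Hcal^{p,q}$. The index theorem for families \cite{AS}, which does not
require $s$ to be holomorphic, gives
\[
\sum_q(-1)^qd^{p,q}=m_p .
\]
Consequently
\[
\int_{S^2}s^*g_{\rm BCOV}=\sum_{p,q}(-1)^{p+q}\,p\,d^{p,q}
=\sum_p(-1)^p\,p\,m_p=-D'(-1),
\]
and this vanishes by Lemma~\ref{lem:D}.
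\end{proof}

\subsection{Proof of the corollaries}
\label{ssec:cor}

By \eqref{eq:Hodge_sym}, the degrees satisfy
\begin{equation}\label{eq:d_sym}
d^{q,p}=-d^{p,q},\qquad d^{n-q,n-p}=d^{p,q}.
\end{equation}
In particular $d^{p,p}=0$. We also need the following standard consequence of
the contractibility of symmetric spaces.

\begin{lemma}\label{lem:classical}
If $k$ is odd, then $\sum_{p\ \mathrm{even}}d^{p,k-p}=0$. If the family is
classical in degree $k$, then $d^{p,k-p}=0$ for all $p$.
\end{lemma}

\begin{proof}
The local system $s^*R^kf_*\rr$ is constant, and so is $Q_k$. Recall that the
maximal positive subspaces of a nondegenerate real symmetric or Hermitian form
make up a contractible space, and likewise for negative ones. A subbundle of a
constant bundle with such fibers is therefore trivial.

If $k$ is odd, the Hermitian form $iQ_k(u,\bar v)$ is definite on
$\bigoplus_{p\ \mathrm{even}}\Hcal^{p,k-p}$, and definite of the opposite sign
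on its orthogonal complement. This proves the first claim.

For the second claim we go through Definition~\ref{def:classical}. In the first
case the Hodge bundles are flat. In the second case, the first claim and
\eqref{eq:d_sym} give the result. In the third case we may assume
$h^{m+1,m-1}=1$. The real points of $\Hcal^{m+1,m-1}\oplus\Hcal^{m-1,m+1}$ form
a maximal definite subspace for $Q_k$, so this real plane bundle is trivial
over $S^2$. It is isomorphic to the real bundle underlying
$s^*\Hcal^{m+1,m-1}$, whose Euler number is $d^{m+1,m-1}$. Hence
$d^{m+1,m-1}=0$, and \eqref{eq:d_sym} handles the other two types.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Toledo}]
Let $g^+$ and $g^-$ be the sums of the $g_k$ over even and odd $k$. By
Theorem~\ref{th:BCOV}, $g^+-g^-$ is aspherical. By Lemma~\ref{lem:classical},
one of $g^+$ and $g^-$ is aspherical. So both are, and $g=g^++g^-$ is the
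pullback of a class $\xi\in H^2(\pi_1X;\rr)$.

By Theorem~\ref{th:Griffiths}, $g$ is represented by a semipositive
$(1,1)$-form $\theta$ whose rank at each point is that of the period map. If
$X$ is compact with K\"ahler form $\kappa$, and $1\leq j\leq r$, then
$\theta^j\wedge\kappa^{\dim X-j}$ is nonnegative, and positive on a nonempty
open set. Hence $g^j\neq0$, and so $\xi^j\neq0$.

If $r=0$, the Hodge decompositions are flat. The monodromy then preserves both
the positive definite Hodge metric and the integral lattice, so it is finite.
Infinite monodromy therefore implies $r\geq1$. Finally, if the period map is an
immersion, then $\theta$ is a K\"ahler form.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
Write $G_k=\int_{S^2}s^*g_k$. Every family is classical in degrees $0$, $1$,
$2n-1$ and $2n$. By \eqref{eq:d_sym}, it is enough to show that $d^{p,q}=0$ for
$p+q\leq n$, and we have
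\[
G_{2n-k}=G_k,\quad G_2=2d^{2,0},\quad G_3=3d^{3,0}+d^{2,1},\quad
G_4=4d^{4,0}+2d^{3,1}.
\]
The first claim of Lemma~\ref{lem:classical} gives $d^{2,1}=d^{3,0}$, so that
$G_3=4d^{3,0}$.

In case (1), Theorem~\ref{th:BCOV} reads $2G_2-G_3=0$. Thus
$d^{2,0}=d^{3,0}=d^{2,1}$. If $h^{3,0}=0$ the second of these numbers is zero.
If $h^{2,0}\leq1$ the first one is zero, by Lemma~\ref{lem:classical}.

In case (2), the family is classical in all degrees other than $4$. So
Theorem~\ref{th:BCOV} reads $4d^{4,0}+2d^{3,1}=0$, and it remains to see that
$d^{4,0}=0$. This is clear if $h^{4,0}=0$. If the fibers have trivial canonical
bundle, then $\Omega^4_{\Ycal/X}=f^*\Hcal^{4,0}$, so $c=-d^{4,0}h$ on $P$. By
\eqref{eq:split} and \eqref{eq:a}, $a'_c=-d^{4,0}\,\mathrm{id}$. Since
$H^{\rm even}(M)\neq0$, Proposition~\ref{prop:vanishing} gives $d^{4,0}=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:chi}]
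We have $TP\simeq T^v\oplus\pi^*TS^2$ and $Q_y(2h)=(1+y)+(1-y)h$. Hence
\[
\chi_y(P)=(1-y)\chi_y(M)+(1+y)D(y),
\]
and we must show that $D=0$. We use Lemma~\ref{lem:D}. If $n=1$ then
$D=m_0(1+y)$, and if $n=2$ then $D=m_0(1-y^2)$. In both cases $D'(-1)=0$ forces
$m_0=0$.

If $n=3$ then $D=m_0(1+y^3)+m_1(y+y^2)$, and $D'(-1)=0$ gives $m_1=3m_0$. The
subspace $\iota_!H^2(M)$ of $H^4(P)$ is isotropic because $h^2=0$. It has half
the dimension, by \eqref{eq:split} and the equality $b_2(M)=b_4(M)$. So the
signature of $P$ vanishes. By the signature theorem it equals
$\chi_1(P)=2D(1)=4(m_0+m_1)$. Therefore $m_0=m_1=0$.
\end{proof}

\section{Relation with circle actions and mapping class groups}
\label{sec:relation}

\subsection{Circle actions and twistor families}

Suppose that $P$ is obtained from a Hamiltonian circle action with isolated
fixed points. By localization, $\int_Pc_1c_n$ is, up to sign, the sum of all
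the weights at all the fixed points. Theorem~\ref{th:Ham} then says that this
sum is zero. It extends this classical fact to loops in $\Ham(M)$, which need
not have any fixed point.

Other vertical Chern numbers need not vanish. The one-point blow-up of
$\cc P^2$ has a circle action with weights $(1,1)$, $(-1,2)$, $(-2,-1)$ and
$(-1,1)$. These add up to zero, whereas
\[
\pm\int_Pc_1^3=\sum_{\text{fixed points}}\frac{(w_1+w_2)^3}{w_1w_2}
=8-\frac12-\frac{27}2+0=-6 .
\]

The closed form in Definition~\ref{def:family} cannot be omitted. The twistor
family of a K3 surface is a holomorphic submersion onto $\cc P^1$ with K\"ahler
fibers. It has $c_1(T^v)=2h$, so that $\int c_1c_2=48$.

\subsection{Symplectic mapping class groups}

Let $M$ be a closed connected symplectic $2n$-manifold with $H^1(M;\rr)=0$, so
that the identity component of $\Symp(M)$ is $\Ham(M)$. Integrating $c_1c_n$
along the fibers of the universal bundle gives a class in
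$H^2(B\Symp(M);\rr)$. By Theorem~\ref{th:Ham} it is aspherical. It therefore
comes from a unique class
\[
\kappa_M\in H^2\big(\pi_0\Symp(M);\rr\big),
\]
an analogue of the first Miller--Morita--Mumford class. Take a polarized family
with fiber $M$. The computation of Section~\ref{ssec:BCOV}, applied to closed
surfaces in $X$, shows that $g_{\rm BCOV}$ is $-\frac1{12}$ times the fiber
integral of $c_1c_n$. So the class on $\pi_1X$ given by Theorem~\ref{th:BCOV}
is the pullback of $-\kappa_M/12$ by the symplectic monodromy
$\pi_1X\to\pi_0\Symp(M)$.

We do not know whether Corollary~\ref{cor:chi} holds for fibers of dimension
eight or more. In those dimensions our argument controls only the derivative of
$D$ at $y=-1$.

\end{document}
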